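# Logarithmic approximation for the art gallery problem in arbitrary polygons

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time algorithm that places point guards seeing all of a polygon with n vertices. Its approximation ratio is O(log OPT) for simple polygons and O(log n) for polygons with holes. The latter is optimal up to a constant factor unless P = NP. No general position assumption is needed. On a real RAM, the running time is polynomial in n alone. For rational input, a variant runs in polynomial time on a Turing machine. The slope intervals in our analysis resemble the sweep-sequences that Conradi and Driemel introduced for subtrajectory clustering.

## 1. Introduction

A *polygon* P is a compact connected region bounded by pairwise disjoint simple closed polygonal curves. Let V be its vertex set and n = |V|. Two points *see* each other if the segment between them lies in P.

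Let Γ = P (*point guards*) or Γ = ∂P (*perimeter guards*). The art gallery problem asks for a smallest subset of Γ that sees every point of P. We write k for this minimum size. Since V sees P, we have k ≤ n.

### Previous results

For guards restricted to vertices, Ghosh gave an O(log n)-approximation in 1987 [13]. With point guards, the set of possible positions is infinite. The problem is ∃ℝ-complete [1], and optimal guards may have to be irrational [2]. With holes, ratio o(log n) is NP-hard to achieve [11, 15]. The known algorithms are as follows.

- Efrat and Har-Peled [10] approximate the best solution on a fine grid. They do not compare it with k.
- Deshpande, Kim, Demaine and Sarma [9] proposed a pseudopolynomial discretization. Bonnet and Miltzow [3] showed that it need not terminate.
- Bonnet and Miltzow [3] gave the best previous result, a randomized O(log k)-approximation for simple polygons. It assumes integer coordinates, no three collinear vertices, and that no three lines spanned by vertices meet at a non-vertex point of P. Its number of arithmetic operations depends on the bit length. They expected that the general position assumption could be removed, but only with new ideas.
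- Elbassioni [12] gave a polylogarithmic approximation for arbitrary rational polygons that leaves a small fraction of the area unguarded.
- King and Kirkpatrick [14] obtained ratio O(log log k) in simple polygons for a given finite set of perimeter positions. Their extension to the whole perimeter is pseudopolynomial and relies on [9].

Das, Filtser, Katz and Mitchell [8] record that an unconditional O(log k)-approximation is unknown, as is a polynomial-size candidate set sufficient for a good approximation. Elbassioni [12] records in December 2025 that no polylogarithmic approximation is known for the general problem.

### New results

Our real RAM uses only +, −, ×, ÷ and comparisons. Logarithms in approximation ratios are read as being at least 1.

**Theorem 1 (candidates).** For every polygon, a deterministic real RAM algorithm computes in n^{O(1)} steps a finite set C ⊂ Γ with nonnegative weights of total at most 20k, such that every point of P sees weight at least 1.

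**Theorem 2 (approximation).** The following ratios are achievable deterministically:

1. O(log n) for all polygons;
2. O(log k) for simple polygons, and for any fixed number of holes;
3. O(log log k) for perimeter guards in simple polygons.

Each is achievable (A) in n^{O(1)} real RAM steps for arbitrary real coordinates, and (B) in polynomial time on a Turing machine for rational coordinates.

**Theorem 3 (rational guards).** Every rational polygon is seen by at most 39k points of Γ whose coordinates are rational numbers of polynomial bit length.

### Method

Conradi and Driemel [7] solve a covering problem without constructing its set system. Their candidates form a two-parameter family of intervals. Their key idea is to split this family into *sweep-sequences*, along which both endpoints move monotonically, with a constant number of sequences for each dyadic length. They also cover a coarse target first and deal with the remainder afterwards, as we do in Section 5.

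Visibility has a similar structure. A point p looking between two vertices determines an interval of slopes. As p moves vertically, these intervals form a sweep-sequence. The horizontal distance from p to the vertices determines the scale.

Here, however, the number of scales is not bounded in terms of n. We sweep the scales in order and use two measures of progress. Each round inserts a slope into a new interval of an optimal guard, or into a new interval of every insufficiently covered point. Each guard and each point has fewer than n² intervals.

We also use iterative reweighting [5, 6], the replacement of a guard by surrounding points [3, 9], and the familiar smallest-first piercing argument, which [8] applies to guarding. No theorem of [7] is needed.

## 2. Windows

Let α(z) denote the abscissa of a point z. After a shear with an integer parameter at most n², the vertices have distinct abscissae.

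A *pair* is a segment c = vw between distinct vertices. It need not lie in P. Let D₀ be the set of slopes of all pairs.

For a finite set of slopes D ⊇ D₀, let 𝓛(D) consist of the lines through a vertex that are vertical or have slope in D. A *D-cell* is the closure of a two-dimensional face of this arrangement inside P. Let C(D) be the set of arrangement vertices in Γ. Then V ⊂ C(D) and |C(D)| ≤ n²(|D|+1)².

For g ∈ Γ, fix a set X_D(g) ⊂ C(D) of at most three corners of one D-cell such that g ∈ conv X_D(g). If Γ = ∂P, take the endpoints of an arrangement edge in ∂P that contains g.

A point of P is *generic* if it lies on no line of 𝓛(D₀). Generic points are interior and dense in P. Visibility is a closed relation, so a finite set that sees a dense subset of P sees all of P.

For a pair c and a point z, let

J_c(z) = {d ∈ ℝ : the line through z with slope d meets c}.

The pair c is *lateral* to a generic point p if it misses the vertical line through p. In that case J_c(p) is a compact interval.

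The first lemma describes the only way in which replacing a guard by corners can fail.

**Lemma 4 (window).** Let σ be a D-cell, X a set of its corners, and g ∈ conv X. Suppose that a generic point p is seen by g but by no point of X. Then there is a pair c = vw with the following properties.

- (a) Each of the lines pv and pw has points of X strictly on both sides.
- (b) The line vw separates p from int σ. The segment pg meets c, and every y ∈ σ for which the segment py meets c sees p.
- (c) The segment c is disjoint from conv X.
- (d) The pair c is lateral to p, and J_c(p) ∩ D = ∅. The set J_c(g) is an interval that meets J_c(p), and its interior is disjoint from D.

*Proof.* The cell σ is convex and lies in P, so p ∉ σ. The directions of the rays from p that meet σ form an interval of angle less than π. On each such ray, p sees all the points of σ or none. Call the direction *visible* in the first case.

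The visible directions form a closed set. Let [θ₁, θ₂] be its component containing the direction of g. Since g ∈ conv X and X has no visible direction, X has a direction below θ₁ and one above θ₂. Thus the rays θ₁ and θ₂ contain points y₁, y₂ ∈ int σ.

The segment py₁ lies in P, but some arbitrarily close segments from p do not. Hence it touches ∂P. It cannot touch the relative interior of an edge: p is not on the line of that edge, so the segment would cross it. Therefore py₁ contains a vertex v, which is unique because p is generic.

Near v, the complement of P is an open sector that misses py₁, so it lies on one side of the line pv. Directions slightly to the other side are visible, which gives θ₁ < θ₂. In the same way py₂ contains a vertex w, and w ≠ v. This proves (a).

The line vw belongs to 𝓛(D) and separates p from y₁, hence from int σ. For y ∈ σ, the segment py meets c exactly when the direction of y lies in [θ₁, θ₂]. This proves (b).

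Now let d be a slope in D or the vertical direction. Let φ be a nonzero linear function that is constant in direction d. By symmetry assume φ(v) ≤ φ(w). The lines φ = φ(v) and φ = φ(w) miss int σ. We make two claims.

- *The closed strip φ(v) ≤ φ ≤ φ(w) does not contain p.* Otherwise φ(y₁) ≤ φ(v) ≤ φ(y₂), and the segment y₁y₂ ⊂ int σ meets the line φ = φ(v).
- *The open strip misses σ.* Otherwise it contains int σ. Then φ(y₁) > φ(v) gives φ(p) < φ(v), while φ(y₂) < φ(w) gives φ(p) > φ(w).

By the second claim for the vertical direction, σ misses the relative interior of c. If v ∈ conv X, then v is a corner of σ, because it is an arrangement vertex. Hence v ∈ X. This is impossible because v sees p. The same holds for w, which proves (c).

The first claim shows that c is lateral to p and that J_c(p) ∩ D = ∅. By (b) and (c), g is not on the line vw. By the second claim, α(g) is not strictly between α(v) and α(w). So the slope of the line gt is continuous and strictly monotone for t ∈ c, and finite except possibly at an endpoint. Hence J_c(g) is an interval. Its interior misses D by the second claim. Finally, the slope of pg lies in both intervals. ∎

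## 3. The sweep

Define depth(p) = min_{u∈V} |α(p) − α(u)|. Halve each vertical slab between consecutive vertex abscissae. The resulting 2(n−1) closed slabs are the *zones*.

**Lemma 5.** Let p and q be generic points in one zone with depth(p) ≤ 2 depth(q), and let c be lateral to them. If J_c(p) meets J_c(q), then it contains an endpoint or the midpoint of J_c(q).

*Proof.* Fix a vertex u. For z in the zone, |α(z) − α(u)| has either the form a + depth(z) with a constant a ≥ 0, or the form b − depth(z) with a constant b ≥ 2 depth(z). In both cases

|α(p) − α(u)| ≤ 2|α(q) − α(u)|.  (1)

Write c = vw, where v is the endpoint horizontally nearer to the zone. Let d_c be the slope of c, and let η(z) be the signed vertical offset of z from the line vw. The endpoints of J_c(z) are d_c + η(z)/(α(z) − α(u)) for u = v, w. Both lie on the same side of d_c. Therefore

$$
|J_c(z)|=\frac{|\eta(z)|\,|\alpha(v)-\alpha(w)|}{|\alpha(z)-\alpha(v)|\,|\alpha(z)-\alpha(w)|}
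=\operatorname{dist}(d_c,J_c(z))\,\frac{|\alpha(v)-\alpha(w)|}{|\alpha(z)-\alpha(v)|}.\tag{2}
$$

If J_c(p) contains no endpoint of J_c(q), then J_c(p) ⊂ J_c(q), so J_c(p) is at least as far from d_c. By (1) and (2), |J_c(p)| ≥ |J_c(q)|/2. Hence J_c(p) contains the midpoint. ∎

Let Z be the set of generic points. Fix an integer κ ≥ 1, which is a guess for k. Fix also a slope set D and positive weights ω on C = C(D).

A point is *light* if the candidates that see it have total weight less than ω(C)/(10κ). A set E of slopes *promotes* a point p ∈ Z if some pair c lateral to p satisfies

J_c(p) ∩ D = ∅ and J_c(p) ∩ E ≠ ∅.

**Procedure Sweep.** Put K = 4κn³ and E = ∅. For i = 1, …, K:

1. Let U be the set of light points of Z that E does not promote. If U is empty, stop and call the sweep *successful*.
2. Choose qᵢ ∈ U whose depth is at least half the supremum of the depths in U.
3. For every pair c lateral to qᵢ, add the endpoints and the midpoint of J_c(qᵢ) to E.

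A sweep that chooses all K points is *full*. Both D and ω stay fixed during a sweep.

A sweep takes a number of steps polynomial in n, κ and |D|. To see this, form the arrangement of 𝓛(D ∪ E), the zone boundaries, and all lines joining a candidate to a vertex. On each relatively open face in Z, lightness and promotion are constant and depth is affine. Among the faces in U, find a deepest corner of a closure. Take qᵢ halfway between this corner and a relative interior point of its face.

Fix an optimal guard set G for the analysis. Let N be the union of the sets X_D(g) over g ∈ G, so that |N| ≤ 3k. A sweep *makes progress* if, for some g ∈ G and some pair c, the interior of J_c(g) misses D but meets the final set E.

**Lemma 6.** Let κ ≥ k. If a full sweep makes no progress, then N sees at least K/2 of its points.

*Proof.* Suppose that more than K/2 = 2κn³ of the points are not seen by N. For each such qᵢ, choose g ∈ G that sees it, and let c be the pair given by Lemma 4 with X = X_D(g). Label qᵢ with g, c and a zone containing qᵢ. There are fewer than κn³ labels, so three points have the same label.

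Let qᵢ and qⱼ, with i < j, be two of these three. The set U only shrinks, so depth(qⱼ) ≤ 2 depth(qᵢ). If J_c(qⱼ) met J_c(qᵢ), then by Lemma 5 it would contain a slope added at step i. Since J_c(qⱼ) misses D, the point qⱼ would then have been promoted and could not have been chosen.

So the three intervals are pairwise disjoint. Each meets the interval J_c(g), and hence the middle one lies in the interior of J_c(g). The middle interval contains a slope of E, while the interior of J_c(g) misses D. Thus the sweep makes progress. ∎

## 4. The real RAM algorithm

**A round.** Given D, put ω ≡ 1 on C = C(D) and T = 30κ⌈log₂|C|⌉. Run at most T sweeps.

- If a sweep is successful, record the probability distribution ω/ω(C) and end the round. The round is *successful*.
- After a full sweep, multiply each weight ω(x) by 1 + |{i : x sees qᵢ}|/K.

At the end of the round, successful or not, add the slopes produced by all its sweeps to D.

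**Lemma 7.** If κ ≥ k, every unsuccessful round contains a sweep that makes progress.

*Proof.* Suppose that all T sweeps are full and none makes progress. The chosen points are light, so each update multiplies ω(C) by at most 1 + 1/(10κ). By Lemma 6, each update multiplies ∏_{x∈N} ω(x) by at least

1 + Σ_{x∈N} |{i : x sees qᵢ}|/K ≥ 3/2.

At the end of the round we therefore have

$$
(3/2)^T\le\prod_{x\in N}\omega(x)\le\omega(C)^{3\kappa}\le |C|^{3\kappa}e^{0.3T}.
$$

Since ln(3/2) > 0.4, this gives T < 30κ ln|C|, a contradiction. ∎

**Proof of Theorem 1.** For κ = 1, 2, …, start afresh with D = D₀ and run at most (κ+1)n² rounds. Stop as soon as n² rounds for the current κ have been successful.

*Termination.* Let κ = k. Once D meets the interior of J_c(g), it does so in all later rounds. By Lemma 7, at most kn² rounds are therefore unsuccessful. So the algorithm stops with some κ ≤ k.

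*Coverage.* Let μ be the average of the n² recorded distributions. The sets C(D) only grow, so μ is a distribution on the final set C.

Fix p ∈ Z. If p is light for a recorded distribution, then the successful sweep of that round promoted p. Thus some interval J_c(p) missed D before the round and meets D after it. This happens at most once for each pair, so in fewer than n²/2 rounds. Hence

μ({x ∈ C : x sees p}) ≥ 1/(20κ) for every p ∈ Z.  (3)

Now let p ∈ P be arbitrary. Since C is finite and visibility is closed, every candidate that sees a generic point sufficiently close to p also sees p. So (3) holds on all of P, and the weights 20κμ are as required.

*Running time.* For each κ there are O(n³) rounds. Each round adds O(TKn²) = O(n⁷ log(n|D|)) slopes. Thus |D| = O(n¹⁰ log(n|D|)), which gives |D| = O(n¹⁰ log n). All arrangements and loops therefore have size n^{O(1)}. ∎

**Proof of Theorem 2(A).** An *ε-net* for μ is a subset of C that sees every point that sees μ-weight at least ε. By (3), any ε-net with ε = 1/(20κ) sees Z.

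1. Choose one point in each face of the final arrangement that lies in Z. There are n^{O(1)} such points. By (3) and averaging, any subset of them has a 1/(20κ) fraction seen by a single candidate. Greedy selection therefore sees all of Z with O(κ log n) candidates.
2. Visibility regions in a polygon with h holes have VC-dimension O(log(h+2)) [16]. For an explicit weighted set system of bounded VC-dimension, an ε-net of size O(ε⁻¹ log ε⁻¹) can be computed deterministically in polynomial time [4].
3. For a simple polygon and a finite weighted set C with V ⊂ C ⊂ ∂P, King and Kirkpatrick [14, Theorem 1] construct an ε-net of size O(ε⁻¹ log log ε⁻¹) in polynomial time.

In each case the result sees Z, and hence all of P. ∎

## 5. The Turing model

The rounds above may increase bit lengths exponentially. To avoid this, we first cover a slightly smaller target using rounded slopes, and then repair the solution.

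Clear denominators, so that after the shear all vertex coordinates are integers of absolute value at most W ≥ 2. For rational δ > 0, let P_δ be the set of points of P at ℓ∞-distance at least δ from every line of 𝓛(D₀).

### 5.1 Covering P_δ

**Lemma 8.** A set S ⊂ Γ that sees P_δ and satisfies the size bounds of Theorem 2 can be computed in time polynomial in n, log W and the bit length of δ.

*Proof.* Put γ = δ/(4W²). By (2), for every p ∈ P_δ and every pair c lateral to p,

|J_c(p)| ≥ γ and J_c(p) ⊂ [−2W/δ, 2W/δ].  (4)

Run the algorithm with Z = P_δ, adding the lines that bound P_δ to the arrangements used to find U. In step 3 of Sweep, replace each slope e by γ⌊e/γ⌋ and γ⌈e/γ⌉.

A closed interval of length at least γ that contains e also contains one of these two numbers. Hence the proof of Lemma 6 is unchanged. So are Lemma 7, inequality (3) and the selection of the net. The number of faces is still n^{O(1)}, independently of δ.

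Every slope now belongs to D₀ or is a multiple of γ of absolute value O(W/δ). Every point used is obtained from such slopes, δ and the vertices by O(1) arithmetic operations. Each weight is a product of at most T fractions with denominator K. Thus all bit lengths are polynomial. ∎

### 5.2 Stability of windows

From now on, write X(g) = X_{D₀}(g). Let 𝓛₁ consist of 𝓛(D₀) and all lines joining a vertex to another point of C(D₀). Let τ be an open two-dimensional face of 𝓛₁ inside P. Each point of C(D₀) sees all of τ or none of it.

**Lemma 9.** In Lemma 4, let D = D₀, X = X(g) and p ∈ τ. Then for every q ∈ τ, property (a) holds with q in place of p. Moreover, every y ∈ σ for which the segment qy meets c sees q.

*Proof.* The lines joining v or w to a point of X miss τ, so (a) holds throughout τ. The line vw separates τ from int σ. Hence the rays qv and qw meet int σ beyond c. By convexity, so does the ray qt for every t ∈ c. Let y(q,t) ∈ int σ be the midpoint of the chord that this ray cuts from σ. It depends continuously on (q,t).

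Let Ω = τ × relint c. We claim that no segment from q to y(q,t) with (q,t) ∈ Ω contains a vertex. Suppose that one contains a vertex u. Then u lies in the open cone spanned by c from q. This remains true for all q ∈ τ, because the lines uv and uw miss τ.

On the ray qu, the boundary point u never coincides with the midpoint of the chord. By continuity it precedes the midpoint for every q ∈ τ, in particular for q = p. The sight segments from p given by Lemma 4(b) then cover a neighbourhood of u. This contradicts u ∈ ∂P and proves the claim.

Since q is generic, it follows that any of these segments that lies in P lies in int P. So the set of (q,t) ∈ Ω whose segment lies in P is both open and closed. It is nonempty by Lemma 4(b), and Ω is connected, so it is all of Ω. Taking limits covers t = v and t = w. Finally, q sees the whole chord because σ is convex. ∎

### 5.3 Repair

**Lemma 10.** For every integer m ≥ 1 there is an explicit δ = W^{−O(m²n²)} with the following property. If S ⊂ Γ has at most m points and sees P_δ, then some S′ ⊂ Γ with |S′| ≤ 13|S| sees P. If S is rational, then S′ is rational and computable in polynomial time.

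*Proof.* For each face τ, fix a *centre*, namely the centroid of three of its corners. Call the corners, edge midpoints and centres of the faces *basic points*. Their coordinates have numerators and denominators at most W^{O(1)}.

Write a ≼ b if a ≤ W^{O(1)}b with an absolute constant in the exponent. Write a ≍ b if a ≼ b and b ≼ a. Every nonzero distance, angle or determinant defined by a constant number of basic points has absolute value ≍ 1. This includes distances between their convex hulls. Let Λ be a fixed power of W that is large enough to dominate the hidden factors below, none of which depends on Λ.

**Construction.** For each g ∈ S, write g = Σ_{x∈X(g)} a_x(g)x as a convex combination. There are at most 3m coefficients. Hence for some ρ ∈ {Λ^{−4j} : 1 ≤ j ≤ 3m+1}, no coefficient lies in [ρΛ⁻², ρΛ]. Call x *major* for g if a_x(g) > ρΛ.

For each g ∈ S, put into S′ the set X(g) and those points

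g + ρ(x − x′), with x ∈ X(g) and x′ ∈ X(g) ∪ {g},

that lie in conv X(g). These are at most 13 points of Γ, and they include g. Set

ε = ρ/Λ, M = mn², δ = Λ^{−(12m+5)(2M+4)}.

Then δ ≤ ε^{2M+4}.

**Test points.** Cut each face τ into triangles b₀b₁b₂, where b₀ is a corner, b₁ is the midpoint of an incident edge, and b₂ is the centre. It suffices to show that S′ sees the interior of each such triangle Δ. Parametrize this interior by

q(r,s) = (1−r)b₀ + r(1−s)b₁ + rs·b₂, for 0 < r, s < 1.

The distance from q(r,s) to any line of 𝓛(D₀) is ≽ rs. So q(r,s) ∈ P_δ whenever rs ≥ ε^{2M+3}.

Suppose that S′ does not see p = q(r,s). Then rs < ε^{2M+3}. For j = 1, …, M+1, define pⱼ as follows.

- *Case A: s ≤ ε.* Put pⱼ = q(max(r,ε), ε^{2j}).
- *Case B: s > ε.* Then r < ε^{2M+2}. Put pⱼ = q(ε^{2j}, s).

In both cases pⱼ ∈ P_δ, and each parameter has changed by at most ε.

Each pⱼ is seen by some g ∈ S. No point of X(g) sees pⱼ, since that point would see all of τ, including p. So Lemma 4 supplies a pair. By pigeonhole, two indices i < j have the same guard g and the same pair c = vw. Let σ be the cell used for X(g), and let H denote distance from the line vw.

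**Step 1: some major corner of g is off the line vw.** Suppose not. Then H(g) ≼ ρΛ⁻² = ε/Λ.

For z ∈ {pᵢ, pⱼ}, the segment gz meets c in a point t, and H(z) = H(g)|z−t|/|g−t|. Lemma 4(c) gives |g−t| ≍ 1. Hence

H(g)·dist(z,c) ≼ H(z) ≼ H(g) ≼ ε/Λ.  (5)

Since c is lateral to the points of τ, the triangle Δ can meet c only in an endpoint of c. Such an endpoint must be b₀, the only arrangement vertex in Δ. Thus dist(q(r′,s′), c) ≽ r′ always, and this distance is ≽ 1 if b₀ ∉ {v,w}. Also, H is affine on Δ, and its value at each corner is 0 or ≍ 1.

*In Case A*, we have H(pⱼ) ≥ εH(b₁)/2, so (5) forces H(b₁) = 0. The line vw then contains the edge of τ through b₁, so H(b₀) = 0. It follows that H(pⱼ)/H(pᵢ) = ε^{2(j−i)} ≤ ε². But (5) shows that this ratio is ≽ ε, a contradiction.

*In Case B*, we have H(pⱼ) ≥ H(b₀)/2, so H(b₀) = 0. Again H(pⱼ)/H(pᵢ) ≤ ε². By (5), this is possible only if b₀ ∈ {v,w}. Now p lies on the segment from b₀ to pⱼ, and gpⱼ meets c. Therefore gp meets c. By Lemma 9, g sees p, a contradiction.

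So g has a major corner x′ with H(x′) ≍ 1. In particular H(g) ≽ ρΛ.

**Step 2: a perturbed copy of g sees p.** Since g does not see p, Lemma 9 shows that gp crosses the line vw outside c. By symmetry, assume that it crosses beyond v.

Apply a similarity, of scale ≍ 1, so that v = (0,0), w = (1,0) and τ lies above the horizontal axis. For y ∈ σ, the segment yp meets the axis at coordinate det(y,p)/(H(y)+H(p)). By Lemma 9,

y sees p whenever 0 ≤ det(y,p) ≤ H(y) + H(p).  (6)

Put u = p/r if v = b₀, and u = p otherwise. Define uⱼ in the same way from pⱼ and its first parameter. If v = b₀, then u = (1−s)b₁ + sb₂. Otherwise v is at distance ≽ 1 from Δ. In either case |u| ≍ 1 and |u − uⱼ| ≼ ε.

Let f(y) = det(y,u). This linear function has the same sign as det(y,p) and at least the same absolute value. We have f(g) < 0, whereas det(g,uⱼ) ≥ 0 because gpⱼ meets c. Hence |f(g)| ≼ ε.

By Lemma 9, some x ∈ X(g) has f(x) > 0. No point of X(g) sees p, so by (6) every such x satisfies f(x) > H(x). Moreover f(x′) ≠ 0, because the line vx′ misses τ. We choose y ∈ S′ as follows.

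- If f(x′) > 0, put y = g + ρ(x′ − g). Then f(x′) > H(x′) ≍ 1, so f(y) − f(g) ≍ ρ.
- If f(x′) < 0, put y = g + ρ(x − x′). This lies in conv X(g) because x′ is major. We have f(y) − f(g) = ρ(|f(x)| + |f(x′)|). If H(x) > 0, then f(x) ≽ 1. If H(x) = 0, then x and x′ are linearly independent, since x ≠ v by Lemma 4(c), and so |f(x)| + |f(x′)| ≽ |u| ≍ 1. Again f(y) − f(g) ≍ ρ.

Since |f(g)| ≼ ε = ρ/Λ, we obtain 0 < f(y) ≼ ρ. On the other hand, H(y) ≥ H(g) − |y−g| ≽ ρΛ. Therefore

0 < det(y,p) ≤ f(y) ≤ H(y).

By (6), y sees p. This contradiction proves the lemma. ∎

**Proof of Theorem 2(B).** Take δ from Lemma 10 with m = n, and compute S by Lemma 8. If |S| > n, output V. Otherwise output the set S′ of Lemma 10. ∎

**Proof of Theorem 3.** Take δ from Lemma 10 with m = 3n, and put γ = δ/(4W²). Let D consist of D₀ and all multiples of γ in [−2W/δ, 2W/δ]. By (4), D meets J_c(p) for every p ∈ P_δ and every pair c lateral to p.

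Let G be an optimal guard set. By Lemma 4(d), the union of the sets X_D(g) over g ∈ G sees P_δ. It consists of at most 3k rational points with O(log(W/δ)) bits each. Lemma 10 turns it into the required set of at most 39k guards. ∎

## 6. Remarks

Theorem 1 is consistent with the counterexample of Bonnet and Miltzow [3]. That example rules out a finite set whose nearby points reproduce the visibility of every possible guard. We never require this of C. We only ask it to support a global fractional cover.

The polynomial running times have large degree, and we have not tried to reduce it. Parts (A) and (B) of Theorem 2 use different variants of the algorithm, and we do not claim that one variant meets both bounds. Whether point guards in simple polygons admit ratio o(log k) remains open.
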